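\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\re}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{A complete characterization of the tail of iterated L\'evy transforms of Brownian motion in Weyl chambers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite reflection group of $\re^d$. Folding a Brownian motion $B$ into a Weyl chamber and removing the local times on the walls gives a new Brownian motion $TB$. For $d=1$ this is L\'evy's transformation $|B|-L$. We prove that a functional of $B$ is a functional of every iterate $T^nB$ if and only if it depends only on the projection of $B$ on the space fixed by $G$. In particular $T$ is exact, hence mixing and ergodic, whenever $G$ fixes no nonzero vector. This carries Ling's recent solution of Yor's problem from the line to every dimension. The method is different, and it allows the group to change at each iteration.
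\end{abstract}

\section{Introduction}
Let $B$ be a real Brownian motion, $\overline B$ its maximum and $L$ its local time at zero. Ob\l\'oj \cite{Ob} determined all local martingales which are functions of $(B,\overline B)$, and transferred the answer to $(|B|,L)$ by L\'evy's equivalence theorem. Behind that equivalence stands a measure preserving map of Wiener space, the \emph{L\'evy transformation}
$$TB=\int\mathrm{sgn}(B)\,dB=|B|-L .$$
The couple $(|B|,L)$ is recovered from $TB$ and its running minimum, so the martingales of \cite[Theorem 2]{Ob} are functionals of $TB$. Yor's ergodicity problem \cite{RY,DEY} asks whether anything survives when $T$ is applied again and again. Dubins and Smorodinsky \cite{DS} solved a discrete version, and Malric \cite{Ma} proved that almost every orbit is dense. Prokaj \cite{Pr} reduced the problem to a recurrence property of the sequence $(T^nB)_1$. Ling \cite{Li} has recently established that property, and concluded that $T$ is exact.

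There is a L\'evy transformation for every finite reflection group. For the symmetric group it sends $d$ Brownian particles to the motions which drive the ranked particles. Ling's proof uses the order of the line in both of its main parts: it follows an interval cut by the zeros of the iterates, and it passes from one zero to another through Skorokhod's formula for the running minimum. As far as we know, ergodicity was not known for any irreducible group of rank at least two.

Here we prove exactness for all finite reflection groups without nonzero fixed vectors. We do not use the theorems of Malric, Prokaj or Ling, so we also get a new proof on the line. The idea is that a tail functional must be almost invariant under reflection in a second mirror, close to the true one. Because local time is rough, each iteration replaces the distance between the two mirrors by its square root. The functional ends up almost invariant under reflection in all parallel mirrors, which is impossible. Studying $T$ through the accumulated signs and reflection couplings goes back to Prokaj \cite{Pr}. Generating many reflections from two is the idea of Chaumont and Vostrikova \cite{CV} and of Brossard and Leuridan \cite{BL}.

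The results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}. Section \ref{sec:exp} comments on the exponents in the proof.

\section{Main results}\label{sec:main}
From now on $B$ is a Brownian motion in $\re^d$ started at $0$, with filtration $(\F_t)$. All $\sigma$-fields are completed. Let $G$ be a finite group generated by linear reflections. Their mirrors are called \emph{walls}. Fix an open chamber $\mathcal C$, and let $\Sigma$ be the set of \emph{simple roots}, that is, the inward unit normals to the faces of $\mathcal C$. The reflection in $\alpha^\perp$ is written $\sigma_\alpha$.

Let $\pi(x)$ be the point of the orbit $Gx$ in $\overline{\mathcal C}$. For $x$ off the walls, let $w(x)$ be the element of $G$ with $w(x)x=\pi(x)$, and put $w=I$ on the walls. The \emph{L\'evy transformation of $G$} is
$$(TB)_t=\int_0^t w(B_s)\,dB_s .$$
It preserves Wiener measure. It is the martingale part of the reflected Brownian motion $\pi(B)$, and the remaining part consists of local times on the faces; see Demni and L\'epingle \cite{DL}.

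\begin{theo}\label{thm:main}
Let $P$ be the orthogonal projection on the space of vectors fixed by $G$. Then
$$\bigcap_{n\ge0}\sigma(T^nB)=\sigma(PB).$$
In particular, if $G$ fixes no nonzero vector then $T$ is exact, hence mixing and ergodic. Otherwise $T$ is not ergodic.
\end{theo}

Thus, when $P=0$, a local martingale adapted to every iterate of $B$ is constant. For the symmetric group,
$$(TB)^i=\sum_j\int\mathbf 1_{\{B^j\text{ has rank }i\}}\,dB^j .$$
So if we repeatedly rank $d$ Brownian particles and remove their collision local times, exactly the centre of mass is remembered.

Theorem \ref{thm:main} follows from a statement in which the group may change. Let $(G_k,\mathcal C_k)_{k\ge0}$ be nontrivial finite reflection groups with chambers, all taken from a finite list. With the obvious notation $w_k,\pi_k,\Sigma_k$, put
$$X^0=B,\qquad X^{k+1}=\int w_k(X^k)\,dX^k .$$

\begin{theo}\label{thm:seq}
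Suppose that
\begin{enumerate}
\item[(i)] for every $k$ and $\alpha^+\in\Sigma_{k+1}$ there is $\alpha\in\Sigma_k$ with $\langle\alpha,\alpha^+\rangle\ne0$;
\item[(ii)] there is $p$ such that $\Sigma_k\cup\dots\cup\Sigma_{k+p-1}$ spans $\re^d$ for every $k$.
\end{enumerate}
Then $\bigcap_k\sigma(X^k)$ is trivial.
\end{theo}

For example, each $G_k$ may consist of the identity and one reflection. Applying the one-dimensional L\'evy transformation alternately in two oblique directions of the plane therefore forgets the whole planar path.

The next result is the $d$-dimensional form of the characterization of Ocone martingales which Dubins, \'Emery and Yor \cite{DEY} showed to be equivalent to ergodicity on the line.

\begin{theo}\label{thm:ocone}
Suppose that $G$ fixes no nonzero vector. Let $N$ be a continuous local martingale in $\re^d$ with $N_0=0$, $\langle N^i,N^j\rangle=\delta_{ij}A$ and $A_\infty=\infty$. Write $N=\beta_A$ with $\beta$ a Brownian motion. Then $\int w(N)\,dN$ has the law of $N$ if and only if $\beta$ and $A$ are independent.
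\end{theo}

Our last statement is the starting point of the proof. Say that a real random variable $a$ is \emph{$(\ep,r)$-spread given $U$} if its conditional law given $U$ dominates a kernel $\nu_U$ with density at most $1/r$ and with $\e\,\nu_U(\re)\ge1-\ep$. This property is kept when $U$ is replaced by a function of $U$. Put $\X^n_t=(X^0_t,\dots,X^{n-1}_t)$.

\begin{prop}\label{prop:seed}
Assume (i) and let $\ep>0$. For all large $n$, all $\alpha\in\Sigma_n$ and all $t>0$, the variable $\langle\alpha,X^n_t\rangle$ is $(\ep,n^{-5}\sqrt t)$-spread given $\X^n_t$.
\end{prop}

\section{Proofs}\label{sec:proofs}
We first deduce Theorems \ref{thm:main} and \ref{thm:ocone} from Theorem \ref{thm:seq}. If $P=0$, the constant sequence $G_k=G$ satisfies (i) and (ii), so $T$ is exact. In general $PB$ and $B'=B-PB$ are independent. The map $T$ fixes the first and acts exactly on the second. Hence, for bounded $\phi$ and $\chi$,
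$$\e[\phi(PB)\chi(B')\mid T^nB]\to\phi(PB)\,\e\chi(B')\quad\text{in }L^2 .$$
Such products are total in $L^2$, and Theorem \ref{thm:main} follows.

In Theorem \ref{thm:ocone} we have $\int w(N)\,dN=(T\beta)_A$. So the equality in law means that $(T\beta,A)$ has the law of $(\beta,A)$. This clearly holds if $\beta$ and $A$ are independent. Conversely, if it holds, then by reverse martingale convergence
$$\e[\phi(\beta)\chi(A)]=\e[\phi(T^n\beta)\chi(A)]\to\e\phi(\beta)\,\e\chi(A).$$

It remains to prove Proposition \ref{prop:seed}, which we do in Part 1, and Theorem \ref{thm:seq}, which we do in Part 2. Positive constants $c,C$ depend only on the finite list of groups and may change from line to line. The norm $\|\cdot\|$ is that of $L^2$. We use three elementary facts.

\smallskip\noindent(A) Put $H^0=I$ and $H^k_t=w_{k-1}(X^{k-1}_t)\cdots w_0(X^0_t)$. Then $dX^k=H^k\,dB$, so each $X^k$ is an $(\F_t)$-Brownian motion. The increments of $X^0,\dots,X^k$ after time $u$ are functions of $\X^k_u$ and of the increments of $B$ after $u$. As long as none of $X^0,\dots,X^{k-1}$ meets a wall of its own group, the matrices $H^0,\dots,H^k$ stay constant. For $g>0$ and $0<\theta\le1/2$,
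\begin{equation}\label{eq:first}
\p\big(\mathrm{dist}(X^k_t,\text{walls})\le g\big)\le\frac{Cg}{\sqrt t},\qquad
\p\big(H^k_1\ne H^k_{1-\theta^2}\big)\le Ck\theta .
\end{equation}

\smallskip\noindent(B) Let $Y$ be a Brownian motion started anywhere. A measure preserving map of paths which does not change $\pi_k(Y)$ a.s.\ does not change $\int w_k(Y)\,dY$. Indeed, take $\chi$ continuous with compact support in $\mathcal C_k$. The Riemann sums of $\chi(\pi_k(Y))$ against $\pi_k(Y)$ converge in probability to $\int\chi(\pi_k(Y))w_k(Y)\,dY$, and we let $\chi\uparrow1$. We fix a Borel version of $Y\mapsto\int w_k(Y)\,dY$ valid for all starting points.

\smallskip\noindent(C) For $\alpha\in\Sigma_k$, call $z=\langle\alpha,Y\rangle$ the \emph{normal part} of $Y$ and $Y-z\alpha$ its \emph{tangential part}. Write $L^x$ for the local time of $z$ at $x$. Choose $q\in\overline{\mathcal C}_k\cap\alpha^\perp$ at distance more than $10$ from all other walls. Let $U_\lambda(\rho)$ be the closed ball with centre $\lambda q$ and radius $\lambda\rho$. If $Y$ stays in $U_\lambda(10)$ during $[t,t']$, Tanaka's formula gives
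\begin{equation}\label{eq:tanaka}
\int_t^{t'}w_k(Y)\,dY=\pi_k(Y_{t'})-\pi_k(Y_t)-\alpha\,(L^0_{t'}-L^0_t).
\end{equation}

\medskip\noindent\textbf{Part 1.} We keep the notation of (C). For $g>0$, a \emph{cell} is an interval $[ig^2,(i+1)g^2]$ with $i$ an integer. It is a \emph{crossing of $x$} if on it $z-x$ starts in $[-g,0]$, ends in $[0,g]$ and stays in $[-2g,2g]$.

\begin{lemm}\label{lem:cross}
(a) Take $N$ independent Brownian bridges of duration $g^2$. Each goes from a point of $[-g,0]$ to a point of $[0,g]$ and is conditioned to stay in $[-2g,2g]$. The sum of their local times at $0$ has a density bounded by $C/(g\sqrt N)$.

(b) Let $A$ be a closed optional set of times. Let $N$ count the crossings of $x$ contained in some interval $[t,t+2g^2]$, $t\in A$, on which $|Y-Y_t|\le g$. Then for $\lambda>0$,
$$\p\Big(\int_AdL^x\ge\lambda,\ N<c\lambda/g\Big)\le Cg/\lambda .$$
\end{lemm}

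\begin{proof}
(a) Let $b\le2g$ be the distance between the ends of a bridge. Without conditioning, its local time exceeds $l\ge0$ with probability $\exp(-((b+l)^2-b^2)/2g^2)$; see \cite{BS}. So it has a density bounded by $C/g$. The conditioning event has probability at least $c$, so such a bound persists. Finally, a sum of $N$ independent variables with densities at most $M$ has density at most $M\sqrt{2/N}$; see Rogozin \cite{Ro} and Bobkov and Chistyakov \cite{BC}.

(b) We may assume that $g/\lambda$ is small. Let $\tau_1$ be the first time in $A$ at which $z=x$, and let $\tau_{i+1}$ be the first such time not less than $\tau_i+2g^2$. The intervals $[\tau_i,\tau_i+2g^2]$ carry all of $\int_AdL^x$. Given the past at $\tau_i<\infty$, the $i$th interval carries a local time of mean at most $2g$ and variance at most $2g^2$. With conditional probability at least $c$, its first cell is a crossing of the required kind.

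Put $j=\lfloor\lambda/4g\rfloor$. By Chebyshev's inequality, the first $j$ intervals carry local time at least $\lambda$ with probability at most $C/j$. Likewise, the probability that $\tau_j<\infty$ and that these intervals yield fewer than $cj/2$ crossings is at most $C/j$.
\end{proof}

For $u>0$ and an integer $J\ge3$, put
\begin{equation}\label{eq:scales}
\lambda_j=e^{jJ}\sqrt u\quad(0\le j\le J),\qquad v=4\lambda_J^2=4e^{2J^2}u .
\end{equation}
Call $j\in\{1,\dots,J\}$ \emph{favourable for $x$} if the following three conditions hold.
\begin{itemize}
\item $z$ visits both $\lambda_j$ and $-\lambda_j$ during each of $[\lambda_j^2,2\lambda_j^2]$ and $[3\lambda_j^2,4\lambda_j^2]$.
\item $Y$ stays in $U_{\lambda_j}(2)$ during $[2\lambda_j^2,3\lambda_j^2]$.
\item $L^x$ increases by at least $\lambda_j$ during $[2\lambda_j^2,\frac52\lambda_j^2]$.
\end{itemize}

\begin{lemm}\label{lem:block}
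Let $Y_0=0$, and let $\kappa_1,\dots,\kappa_J$ be fair $\{0,1\}$-valued coins, independent of each other and of $Y$. Suppose $|x|\le\lambda_1/2$. The conditional probability, given $Y|_{[0,u]}$, that no $j$ with $\kappa_j=1$ is favourable for $x$ is bounded by a variable which does not depend on $x$ and has mean at most $Ce^{-cJ}$.
\end{lemm}

\begin{proof}
The event $A_j=\{|Y_{4\lambda_{j-1}^2}|\le\lambda_j\}$ fails with probability at most $4de^{-2J}$. On $A_j$, given the past at time $4\lambda_{j-1}^2\le\lambda_j^2/2$, the index $j$ is favourable and has $\kappa_j=1$ with probability at least $c$. To see this, scale to $\lambda_j=1$ and use the Markov property at times $2$ and $3$, asking that $Y_2\in U_1(1)$. The required bound is therefore $(1-c)^J+\sum_j\p(A_j^c\mid Y|_{[0,u]})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
Let $\delta_n(r)$ be the least $\ep$ such that $\langle\alpha,X^n_1\rangle$ is $(\ep,r)$-spread given $\X^n_1$ for every $\alpha\in\Sigma_n$. By scaling, the same holds at time $t$ with $r\sqrt t$ in place of $r$. We claim that for small $r$ and $n\le r^{-1/5}$,
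\begin{equation}\label{eq:rec}
\delta_{n+1}(r^{4/5})\le\delta_n(r)+C\exp\big(-c\sqrt{\log(1/r)}\big).
\end{equation}
Since $\delta_0(r)=0$ for $r\le1$, iteration of (\ref{eq:rec}) gives
$$\delta_n(n^{-5})\le C\sum_{i\ge1}\exp\big(-c(5/4)^{i/2}\sqrt{\log n}\big)\to0,$$
which is the proposition.

To prove (\ref{eq:rec}), fix $\alpha^+\in\Sigma_{n+1}$ and choose $\alpha\in\Sigma_n$ by (i). Take $Y=X^n$, $g=r^{3/2}$ and $J=\lfloor\frac15\sqrt{\log(1/r)}\rfloor$. Choose $u$ so that $v=1$ in (\ref{eq:scales}); then $u\ge r^{1/10}$.

Let $\mathcal B$ be the set of $t\in[u,1]$ at which one of $X^0,\dots,X^{n-1}$ is at distance less than $10g$ from its walls. By (\ref{eq:first}), $\e|\mathcal B|\le Cng$. By (A), both $\mathcal B$ and $z-z_u$ are functions of $\X^n_u$ and of the later increments of $B$. If we keep these fixed and integrate $\int_{\mathcal B}dL^0$ over the value of $z_u$ against Lebesgue measure, the occupation formula gives $|\mathcal B|$. As $z_u$ is $(\delta_n(r),r\sqrt u)$-spread given $\X^n_u$, Markov's inequality yields
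$$\p\Big(\int_{\mathcal B}dL^0\ge\lambda_1/2\Big)\le\delta_n(r)+\frac{Cng}{r\sqrt u\,\lambda_1}\le\delta_n(r)+Cr^{1/5}.$$

Call a cell in $[u,1]$ \emph{free} if the following hold.
\begin{itemize}
\item At its left end $Y\in\bigcup_jU_{\lambda_j}(3)$, and $X^0,\dots,X^{n-1}$ are at distance at least $8g$ from their walls.
\item It is a crossing of $0$, and the tangential part of $Y$ stays within $2g$ of its initial position.
\end{itemize}
Apply Lemma \ref{lem:block} with $x=0$, and then Lemma \ref{lem:cross}(b) to the sets
$$\{t\in[2\lambda_j^2,\tfrac52\lambda_j^2]\setminus\mathcal B:\ Y_t\in U_{\lambda_j}(2)\}.$$
Outside an event of probability $\delta_n(r)+Ce^{-cJ}$, there are at least $c\lambda_1/g$ free cells.

On a free cell $Y$ stays within $4g$ of its initial position. By (A), the lower iterates then meet no wall, and their increments over the cell are determined by their initial values and the increment of $Y$.

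Now reveal $\F_u$ and examine the cells in order. On a free cell, reveal only that it is free, the tangential part of $Y$ and the final value of $z$. Elsewhere reveal everything. Let $\K$ be the resulting $\sigma$-field. The values of $X^0,\dots,X^n$ at the ends of all cells and at time $1$ are $\K$-measurable. By the Markov property, given $\K$, the normal parts on the free cells are independent bridges as in Lemma \ref{lem:cross}(a).

By (\ref{eq:tanaka}), $\langle\alpha^+,X^{n+1}_1\rangle$ is a $\K$-measurable variable minus $\langle\alpha^+,\alpha\rangle$ times the sum of the local times of these bridges. When there are at least $c\lambda_1/g$ of them, its conditional density is at most
$$C(g\lambda_1)^{-1/2}\le Cr^{-3/4-1/40}\le r^{-4/5}.$$
Since $\X^{n+1}_1$ is $\K$-measurable, (\ref{eq:rec}) follows.
\end{proof}

\noindent\textbf{Part 2.} Suppose that $\bigcap_k\sigma(X^k)$ is not trivial. We reach a contradiction in five steps.
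\begin{enumerate}
\item The tail gives a sequence of vectors whose successive losses $\ell_k$ are square summable.
\item Two pasts with the same lower iterates give almost the same vector and slightly different mirrors.
\item One iteration takes the square root of the spread of the mirrors and multiplies the error by $\sqrt2$.
\item If the spread is of order one at index $k$, the squared error is at least of order $1/k$.
\item These estimates are incompatible.
\end{enumerate}

\noindent\textbf{Step 1.} Take a bounded nonconstant tail variable $\Xi$. For each $k$, martingale representation gives $\Xi=\e\Xi+\int\langle\gamma^k,dX^k\rangle$, with $\gamma^k$ predictable in the filtration of $X^k$. By uniqueness, $\gamma^k=H^k\gamma^0$ almost everywhere. Choose a time $t$ at which all these identities hold a.s.\ and $\gamma^0_t$ is not a.s.\ zero. By scaling, assume $t=1$. The norm $|\gamma^0_1|=|\gamma^k_1|$ is measurable with respect to every $X^k$, so we may divide by $1+|\gamma^0_1|$. We obtain an $\F_1$-measurable vector $\gamma$ such that
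\begin{equation}\label{eq:gamma}
|\gamma|\le1,\qquad\|\gamma\|>0,\qquad H^k_1\gamma\text{ is }\sigma(X^k)\text{-measurable for all }k .
\end{equation}
From now on all paths are restricted to $[0,1]$.

Fix a small $s>0$ and put
$$F=\e[\gamma\mid B_t-B_s,\ s\le t\le1],\qquad\Delta(s)=\|F-\gamma\| .$$
Then $\Delta(s)\to0$ as $s\to0$. The $\sigma$-fields $\G_k=\F_s\vee\sigma(X^k)$ decrease. Define
$$\Psi_k=\e[H^k_1F\mid\G_k],\qquad\Theta_k=w_k(X^k_1)^{-1}\Psi_{k+1},\qquad\ell_k=\|\Psi_k-\Theta_k\| .$$
These vectors have length at most $1$. By (\ref{eq:gamma}), $\Psi_k=H^k_1\gamma+\Psi_k'$, where $\Psi_k'=\e[H^k_1(F-\gamma)\mid\G_k]$. Moreover $\Psi'_{k+1}=\e[w_k(X^k_1)\Psi_k'\mid\G_{k+1}]$. So $\ell_k^2=\|\Psi_k'\|^2-\|\Psi'_{k+1}\|^2$, and
\begin{equation}\label{eq:loss}
\sum_k\ell_k^2\le\Delta(s)^2,\qquad\|\Theta_k-H^k_1\gamma\|\le\Delta(s).
\end{equation}
By (A) and the choice of $F$, the vector $\Psi_k$ is a function of $\X^k_s$ and of the increments of $X^k$ after $s$. It does not involve $X^k_s$. This is the reason for replacing $\gamma$ by $F$.

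\smallskip\noindent\textbf{Step 2.} For $s\le u<1$, the \emph{past of order $k$ at time $u$} is
$$\h=(B|_{[0,s]},\,X^k|_{[0,u]}).$$
The increments $\beta$ of $X^k$ after $u$ form a Brownian motion independent of $\h$, and together with $\h$ they generate $\G_k$. So we may write $\Psi_k(\h,\beta)$ and $\Theta_k(\h,\beta)$. Let $y(\h)=X^k_u$ and $Y=y(\h)+\beta$.

Let $\alpha\in\Sigma_k$. Consider a measure preserving map of $\beta$ which replaces $Y_t$ by $\sigma_\alpha Y_t$ on some random set of times. By (B) it does not change $X^{k+1}$. Also $w_k(\sigma_\alpha x)=w_k(x)\sigma_\alpha$ off the walls. Hence
\begin{equation}\label{eq:cov}
\text{the map multiplies $\Theta_k(\h,\cdot)$ by $\sigma_\alpha$ if $Y_1$ is reflected, and otherwise fixes it.}
\end{equation}

A \emph{pair} is a coupling $(\h,\h')$ of two pasts of the same order $k$ and time $u$, each having the law described above. With $\beta$ independent of the pair, its \emph{cost} and its \emph{offset} in the direction $\alpha$ are
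$$D=\|\Theta_k(\h,\beta)-\Theta_k(\h',\beta)\|,\qquad a=\langle\alpha,y(\h)-y(\h')\rangle .$$
Note that $\e a^2\le4u$. We call it an \emph{$(\ep,r)$-pair} if $a$ is $(\ep,r\sqrt u)$-spread given $\h$. In terms of the normal part $z$ of $Y=y(\h)+\beta$, the mirror in (\ref{eq:cov}) is $\{z=0\}$ for $\h$ and $\{z=a\}$ for $\h'$.

Take $u=s$, and let $\h,\h'$ be pasts of order $n$ which share the value of $\X^n_s$ and are conditionally independent given it. Then $\Psi_n(\h,\beta)=\Psi_n(\h',\beta)$, by the last remark of Step 1. By Proposition \ref{prop:seed}, for any $\ep>0$ and all large $n$,
\begin{equation}\label{eq:init}
\text{this is an $(\ep,n^{-5})$-pair in every direction $\alpha\in\Sigma_n$, of cost at most $2\ell_n$.}
\end{equation}
How large $n$ must be does not depend on $s$.

\smallskip\noindent\textbf{Step 3.} \emph{Let $\alpha\in\Sigma_k$ and $\alpha^+\in\Sigma_{k+1}$ be non-orthogonal. Let $J\ge3$ and $v=4e^{2J^2}u<1$. Suppose we have an $(\ep,r)$-pair of order $k$ at time $u$, in the direction $\alpha$, of cost $D$. Then there is an $(\ep+Ce^{-cJ},\,e^{-2J^2}\sqrt r)$-pair of order $k+1$ at time $v$, in the direction $\alpha^+$, of cost at most $\sqrt2\,D+2\ell_{k+1}$.}

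Use the scales (\ref{eq:scales}). For a level $a$ and $1\le j\le J$, define a map $\rho^a_j$ of $\beta$ as follows. If $z$ visits $a$ in both $[\lambda_j^2,2\lambda_j^2]$ and $[3\lambda_j^2,4\lambda_j^2]$, reflect $Y$ in $\{z=a\}$ between the first visits in these two intervals. Otherwise do nothing. These maps are commuting involutions. They preserve Wiener measure, by the reflection principle and because they preserve the set of times at which $z=a$. Toss fair coins $\kappa_j$ and let $\rho^a=\prod_j(\rho^a_j)^{\kappa_j}$.

Now let $a$ be the offset of the given pair. Let $\h_+$ and $\h_+'$ be the pasts of order $k+1$ at time $v$ produced by $(\h,\beta)$ and by $(\h,\rho^a\beta)$. Both have the right law. The two paths $Y$ agree after $v$. So they produce the same increments $\beta_+$ of $X^{k+1}$ after $v$, and these are independent of $(\h_+,\h_+')$.

\emph{The cost.} Fix $\h,\h'$ and put $f=\Theta_k(\h,\cdot)-\Theta_k(\h',\cdot)$. By (\ref{eq:cov}), $\Theta_k(\h',\cdot)$ is invariant under $\rho^a$. Averaging $f\circ\rho^a$ over the coins is an orthogonal projection $\Pi$. So the mean over the coins of $\|f-f\circ\rho^a\|^2$ is $2\|f\|^2-2\|\Pi f\|^2\le2\|f\|^2$. As $\rho^a$ does not change $Y_1$, we get
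$$\|\Psi_{k+1}(\h_+,\beta_+)-\Psi_{k+1}(\h_+',\beta_+)\|=\|\Theta_k(\h,\beta)-\Theta_k(\h,\rho^a\beta)\|\le\sqrt2\,D .$$
Replacing $\Psi_{k+1}$ by $\Theta_{k+1}$ adds at most $2\ell_{k+1}$.

\emph{The spread.} The new offset is $Z(\beta)-Z(\rho^a\beta)$, where
$$Z(\beta)=\Big\langle\alpha^+,\int_u^vw_k(Y)\,dY\Big\rangle .$$
It suffices to show that $Z(\rho^a\beta)$ is spread given $(\h,\beta)$. Let $\nu_\h$ be the kernel provided by the hypothesis, restricted to $|a|\le e^{J/2}\sqrt u$. This restriction loses mean mass at most $4e^{-J}$ and ensures that $|a|\le\lambda_1/4$.

For given $a$ and $g$, call a cell \emph{marked} if it is a crossing of $2a$, it lies in some $[2\lambda_j^2,3\lambda_j^2]$, and on it the tangential part of $Y$ stays in $U_{\lambda_j}(2)$. Let $E(a)$ be the event that, for every $g\le|a|$ which is a power of $2$, at least $c\lambda_1/g$ marked cells lie in the time intervals reflected by $\rho^a$. Apply Lemma \ref{lem:block} with $x=2a$, and Lemma \ref{lem:cross}(b) with $A=[2\lambda_j^2,\frac52\lambda_j^2]$. Summing over $j$ and $g$ gives
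$$\e\int\p(E(a)^c\mid\h)\,\nu_\h(da)\le Ce^{-cJ}+Ce^{J/2}\sqrt u/\lambda_1\le Ce^{-cJ}.$$
For fixed $(\h,\beta)$, restrict the product of $\nu_\h$ and the law of the coins to $E(a)$, and let $\mu$ be its image under $Z(\rho^a\beta)$. Then $\mu$ is dominated by the conditional law of $Z(\rho^a\beta)$, and its mean mass is at least $1-\ep-Ce^{-cJ}$.

We bound the density of $\mu$ by a second moment argument, as is done for occupation densities in \cite{Be}. Fix $\h$, two levels $a,b$ in the above range, and coins for each of them. Suppose that
$$\varrho=\min(|a|,\,|a-b|,\,|2a-b|)>0,$$
and let $g\in[\varrho/8,\varrho/4)$ be a power of $2$. On a marked cell for $a$ and $g$, the normal part $z$ avoids the four levels $0,a,b,2b$.

Let $\K$ be generated by the tangential part of $Y$, the set of marked cells, the values of $z$ at the ends of cells, and $z$ outside the marked cells. Given $\K$, the paths $z-2a$ on the marked cells are independent bridges as in Lemma \ref{lem:cross}(a). Since $z$ avoids $a$ and $b$ on these cells, the time intervals reflected by $\rho^a$ and $\rho^b$ are $\K$-measurable.

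On a marked cell, both transformed paths stay in $U_{\lambda_j}(10)$, so (\ref{eq:tanaka}) applies. The normal part of the path transformed by $\rho^b$ is $z$ or $2b-z$, and neither vanishes. The normal part of the path transformed by $\rho^a$ is $2a-z$ on reflected cells and $z$ on the others. Therefore
$$Z(\rho^a\beta)-Z(\rho^b\beta)=(\K\text{-measurable})-\langle\alpha^+,\alpha\rangle\sum_IL^{2a}(I),$$
where $I$ runs over the marked cells reflected by $\rho^a$, and $L^{2a}(I)$ is the local time spent during $I$. The number of these cells is $\K$-measurable, and it is at least $c\lambda_1/g$ on $E(a)$. By Lemma \ref{lem:cross}(a), for every $\eta>0$,
$$\p\big(|Z(\rho^a\beta)-Z(\rho^b\beta)|\le\eta,\ E(a)\big)\le C\eta\,(g\lambda_1)^{-1/2}\le C\eta\,\varrho^{-1/2}u^{-1/4}.$$
As $\nu_\h$ has mass at most $1$ and density at most $1/(r\sqrt u)$,
$$\iint\varrho^{-1/2}\,\nu_\h(da)\,\nu_\h(db)\le C(r\sqrt u)^{-1/2}.$$
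Hence
$$\e\,(\mu\otimes\mu)\{|x-x'|\le\eta\}\le C\eta/\sqrt{ru}.$$
So the convolutions of $\mu$ with $\eta^{-1}\mathbf 1_{[0,\eta]}$ are bounded in $L^2(\p\otimes dx)$. Letting $\eta\to0$, we see that $\mu$ has a density $\varphi$ with $\e\int\varphi^2\le C/\sqrt{ru}$. Discarding the set where $\varphi>e^J/\sqrt{ru}$ loses mean mass at most $Ce^{-J}$. Finally $e^{-J}\sqrt{ru}\ge e^{-2J^2}\sqrt r\sqrt v$, which completes this step.

\smallskip\noindent\textbf{Step 4.} \emph{Given $\ep,r\in(0,1)$, there are $u\in(0,1/4)$ and $K<\infty$, depending only on $\ep$ and $r$, with the following property. Take an $(\ep,r)$-pair of order $k$ at time $u$, in the direction $\alpha$, of cost $D$. Let $\psi=\langle\alpha,\Theta_k\rangle$. For $0<\theta\le1/2$, let $\psi_\theta$ be the conditional expectation of $\psi$ given the past of order $k$ at time $1-\theta^2$. Then}
\begin{equation}\label{eq:costly}
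\|\psi\|^2\le14\ep+C\|\psi-\psi_\theta\|+KD^2/\theta .
\end{equation}

Fix $\h$ and regard $\psi$ as a function of $\beta$; until we integrate over $\h$, norms refer to $\beta$ alone. For a stopping time $\tau$, let $R_\tau$ change the sign of the increments of $z$ after $\tau$. This is a non-anticipating, measure preserving involution. Say that a level $x$ has \emph{defect at most $\delta$} if
$$\|(\psi\circ R_\tau+\psi)\mathbf 1_{\tau<1}\|\le\delta$$
for every stopping time $\tau$ with $z_\tau=x$ on $\{\tau<1\}$. By (\ref{eq:cov}), the level $0$ has defect $0$. For the same reason, the offset of any $\h'$ has defect at most $2\|\Theta_k(\h,\cdot)-\Theta_k(\h',\cdot)\|$.

Put $M=\sqrt{u/\ep}$ and $\delta=2D/\sqrt\ep$. By Markov's inequality, with probability at least $1-5\ep$ the offset lies in $[-M,M]$ and the last bound is at most $\delta$. Now use the spread, and Markov's inequality once more. For $\h$ outside a set of probability $12\ep$, there is a compact set $S\subset[-M,M]$ with Lebesgue measure $|S|\ge r\sqrt u/3$, all of whose points have defect at most $\delta$. Call such $\h$ \emph{good}, and fix one.

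\emph{Moving the mirror.} Let $x_0=0$ and $x_i=x_{i-1}\pm2\xi_i$ for $1\le i\le N$, with $\xi_i\in S$ and given signs. Let $\tau_0\le\dots\le\tau_N$ be the times at which $z$ successively hits $x_0,\dots,x_N$. We claim that if $\tau\ge\tau_N$ is a stopping time with $z_\tau=x_N$ on $\{\tau<1\}$, then
\begin{equation}\label{eq:move}
\|(\psi\circ R_\tau+\psi)\mathbf 1_{\tau<1}\|\le4N\delta .
\end{equation}
We fold the path so that it goes from $0$ to $\xi_i$ and back while $z$ goes from $x_{i-1}$ to $x_i$. At $\tau_{i-1}$ the folded path is at $0$, and we reflect there if the orientation requires it. When $z$ next hits $(x_{i-1}+x_i)/2$, the folded path is at $\xi_i$, and we reflect again.

This defines a composition $Q$ of a fixed number $l\le2N$ of maps $R_{\tau'}$. Each $\tau'$ is a stopping time at which the current path is at a level in $S\cup\{0\}$. By the triangle inequality,
$$\|(\psi\circ Q-(-1)^l\psi)\mathbf 1_{\tau<1}\|\le2N\delta .$$
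At time $\tau$ the folded path is at $0$, and applying $R_\tau$ before $Q$ amounts to reflecting the folded path after that time. Hence $\psi\circ Q\circ R_\tau=-\psi\circ Q$ on $\{\tau<1\}$. This event is invariant under $R_\tau$, and (\ref{eq:move}) follows.

\emph{Reaching every level.} We use a pigeonhole form of Steinhaus's theorem. Let $n_1=\lceil9/(r\sqrt\ep)\rceil$, so that $n_1|S|\ge3M$. For $|x|\le M$, the sets $S+jx/n_1!$, $0\le j\le n_1$, lie in an interval of length $3M$, so two of them meet. Thus $jx/n_1!\in S-S$ for some $1\le j\le n_1$. Consequently $x$ is a sum of at most $n_2=2\,n_1!$ elements of $\pm S$.

The set $S$ also contains a point $\xi$ with $|\xi|\ge|S|/2$. Put $\Lambda=1+\ep^{-1/2}$. Every $x\in[-\Lambda,\Lambda]$ is then the end of a chain $(x_i)$ of the following form. It starts with at most $n_2$ steps inside $[-2n_2M,2n_2M]$. It continues with at most $\Lambda/|\xi|$ equal steps of length $2|\xi|$.

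Let $E$ be the event that $z$ crosses $[-2n_2M,2n_2M]$ at least $n_2+1$ times during $[u,1/2]$. On $E$ the first part of the chain is completed by time $1/2$, so any later visit to $x$ occurs at or after $\tau_N$. The number $n_2$ does not depend on $u$, and $M$ is a fixed multiple of $\sqrt u$. By scaling and recurrence we can therefore fix $u$ so small that $\p(E)\ge1-\ep$.

Put $t=1-\theta^2$. On $E$ let $\tau^x$ be the first visit to $x$ after $t$, and off $E$ let $\tau^x=\infty$. By (\ref{eq:move}), for good $\h$ and all $|x|\le\Lambda$,
$$\|(\psi\circ R_{\tau^x}+\psi)\mathbf 1_{\tau^x<1}\|\le K_1D,$$
where $K_1$ depends only on $\ep$ and $r$. But $\psi_\theta\circ R_{\tau^x}=\psi_\theta$. Therefore
$$\|\psi_\theta\mathbf 1_{\tau^x<1}\|^2\le K_1^2D^2+2\|(\psi-\psi_\theta)\mathbf 1_{\tau^x<1}\|^2 .$$

Integrate this over $x\in[-\Lambda,\Lambda]$ and over good $\h$. Let $\mathcal R$ be the length of the range of $z$ on $[t,1]$. The integral $\int\mathbf 1_{\tau^x<1}\,dx$ is at most $\mathcal R$. It is at least $\mathcal R\wedge1$ on $E\cap\{|z_t|\le\Lambda-1\}$. The variable $\mathcal R$ is independent of the past at time $t$, with $\e(\mathcal R\wedge1)\ge c\theta$ and $\|\mathcal R\|\le C\theta$. Using $|\psi|\le1$ and the Cauchy--Schwarz inequality, we get
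$$c\theta\,(\|\psi_\theta\|^2-14\ep)\le2\Lambda K_1^2D^2+C\theta\|\psi-\psi_\theta\| .$$
Since $\|\psi\|^2\le\|\psi_\theta\|^2+\|\psi-\psi_\theta\|$, this proves (\ref{eq:costly}).

\smallskip\noindent\textbf{Step 5.} Suppose $y_{j+1}\in G_jy_j$, where $y_j$ is mapped to $y_{j+1}$ by a fixed element of $G_j$. The quadratic form
$$y_k\mapsto\sum_{j=k}^{k+p-1}\sum_{\alpha\in\Sigma_j}\langle\alpha,y_j\rangle^2$$
is positive definite. Indeed, if it vanishes then each $y_j$ is fixed by $G_j$. So all the $y_j$ are equal, and they vanish by (ii). There are only finitely many such forms. Apply this to $y_j=H^j_1\gamma$. We find $b_0>0$ such that, among any $p$ consecutive integers, there is a $k$ and a root $\alpha_k\in\Sigma_k$ with
$$\|\langle\alpha_k,H^k_1\gamma\rangle\|^2\ge b_0 .$$
Call such $k$ \emph{active}. For active $k$ let $\psi=\langle\alpha_k,\Theta_k\rangle$. By (\ref{eq:loss}), $\|\psi\|^2\ge b_0-2\Delta(s)$.

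Next we bound $\|\psi-\psi_\theta\|$. Put $t=1-\theta^2$ and $V=H^k_t\,\e[\gamma\mid\F_t]$. The increments of $X^k$ after $t$ are independent of $\F_t$, so $\e[V\mid\G_k]$ is a function of the past of order $k$ at time $t$. As $H^k_1\gamma$ is $\G_k$-measurable, (\ref{eq:first}) and (\ref{eq:loss}) give
$$\|\psi-\psi_\theta\|\le\Delta(s)+\|H^k_1\gamma-V\|\le\Delta(s)+C\sqrt{k\theta}+\|\gamma-\e[\gamma\mid\F_t]\| .$$
Take $\theta=\ep^2/k$. For $s$ small and $k$ large, the right-hand side is at most $C\ep$. Fix $\ep$ so small that, for such $s$ and $k$, inequality (\ref{eq:costly}) implies
\begin{equation}\label{eq:lower}
D^2\ge\frac{b_0\,\ep^2}{2Kk}.
\end{equation}

With the constants of Step 3, choose $J_*\ge3$ such that $\sum_{J\ge J_*}Ce^{-cJ}\le\ep/2$. Put
$$r=\exp\Big(-5-2\sum_{j\ge0}2^{-j}(J_*+j)^2\Big).$$
Let $u$ and $K$ be given by Step 4 for these $\ep$ and $r$. For a large integer $m$, take
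$$s=s_m=u\prod_{j=0}^{m-1}\big(4e^{2(J_*+j)^2}\big)^{-1}.$$

Let $k=n+m$ be active, with $2^{m-1}\le\log n\le2^m$. By (i), choose roots $\alpha_j\in\Sigma_j$ for $j=k-1,\dots,n$, each non-orthogonal to $\alpha_{j+1}$. Start from the pair (\ref{eq:init}), with $\ep/2$ in place of $\ep$. Apply Step 3 $m$ times, with $J=J_*+m-1,\dots,J_*$ in this order. We arrive at time $u$ with an $(\ep,r')$-pair of order $k$ in the direction $\alpha_k$, where
$$\log(1/r')=2^{-m}\,5\log n+2\sum_{j<m}2^{-j}(J_*+j)^2\le\log(1/r).$$
So it is an $(\ep,r)$-pair, and (\ref{eq:lower}) holds for it. On the other hand its cost satisfies $D\le2\sum_{i=0}^m2^{(m-i)/2}\ell_{n+i}$. By the Cauchy--Schwarz inequality,
$$D^2\le C\,2^m\sum_{i=0}^m2^{-i/2}\ell_{n+i}^2 .$$
Sum over all these active $k$. The sum of their reciprocals is at least $c\,2^m/p$. With (\ref{eq:loss}) and (\ref{eq:lower}) we obtain
$$\frac{c\,b_0\,\ep^2}{pK}\,2^m\le C\,2^m\,\Delta(s_m)^2 .$$
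Here $b_0,\ep,p,K$ do not depend on $m$, while $\Delta(s_m)\to0$. This contradiction proves Theorem \ref{thm:seq}. \qed

\section{The balance of exponents}\label{sec:exp}
This section is only a comment on the proof. The exponent $5$ in Proposition \ref{prop:seed} is unimportant: any polynomial spread becomes of order one after $\log_2\log n+O(1)$ square roots.

The factor $\sqrt2$ in Step 3 does matter. It makes the squared cost grow by a total factor of order $\log n$. The squared losses are then at least of order $1/(n\log n)$ on average, and this is only just not summable. One deterministic reflection would give the factor $2$ in place of $\sqrt2$, and the argument would fail. This is why we toss coins. The times are rescaled most at the first applications of Step 3, because the later square roots absorb what is lost there.

On the line, Ling's proof \cite{Li} also ends with a borderline logarithmic comparison. It concerns a different quantity, the successive records of $|(T^nB)_1|$.

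\section{Closing remarks}
Ob\l\'oj's theorems list the martingales which can be written with the position and the local time. Theorem \ref{thm:main} shows what happens when the underlying folding is repeated. In any dimension, the only information never lost is that which the mirrors do not touch.

Several questions remain open. We have not shown that $T$, or its natural extension, is isomorphic to a Bernoulli shift, as Dubins and Smorodinsky \cite{DS} did for their discrete model. We give no rate of mixing. Condition (i) of Theorem \ref{thm:seq} is used only to pass noise from one iterate to the next, and we do not know whether (ii) alone is sufficient.

\end{document}
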